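\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\X}{\mathfrak X}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Span}{span}

\title[Strong approximation in positive genus]{Strong approximation for $\SL(2)$--characters\\ of surfaces of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The pure mapping class group $\Gamma$ of a surface of genus $g\ge1$ permutes the conjugacy classes of surjections of its fundamental group onto $\SL(2,\Fp)$ with prescribed monodromy at the punctures. Let $m$ be the number of punctures with noncentral monodromy, and let $p$ exceed an absolute constant. For $2g+m\ge5$ the action is transitive. For $g=1$, $m=2$ it is transitive if the two traces are not equal up to sign. For the closed surface of genus two it is not transitive. For a closed surface of genus at least three, $\Gamma$ is also transitive on surjections onto $\SL(2,\Z/N)$ whenever $N$ has no small prime factor, and all of them lift to $\SL(2,\Z)$.
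\end{abstract}

\maketitle

\section*{Introduction}

Let $\Sigma$ be an oriented surface of genus $g$ with $n$ punctures. Its pure mapping class group $\Gamma$ acts by outer automorphisms on the fundamental group
\[
\pi=\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n\mid [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_n=1\rangle .
\]
Let $p$ be a prime and $G=\SL(2,\Fp)$. Given conjugacy classes $C_1,\dots,C_n$ of $G$, let $\X$ be the set of $G$--conjugacy classes of surjections $\rho\colon\pi\to G$ with $\rho(c_j)\in C_j$. The $\Gamma$--orbits in $\X$ are the connected components of the moduli space of $G$--covers with this local monodromy. The strong approximation problem asks whether there is only one.

For $(g,n)=(1,1)$ the characters lie on a cubic surface
\[
x^2+y^2+z^2-xyz-2=\kappa .
\]
Transitivity up to conjugation by $\GL(2,\Fp)$ was conjectured by McCullough and Wanderley \cite{McW}. For large $p$ it is now a theorem, due to Bourgain--Gamburd--Sarnak \cite{BGS} and Chen \cite{Chen24} when $\kappa=-2$, and to Kingsbury-Neuschotz \cite{KN} and Chen \cite{Chen26} in general. For other fixed $(g,n)$ the problem has been open. The introduction of \cite{Chen26} singles out $(1,1)$ as the only case with even a conjectural answer.

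\begin{thmA}
There is a constant $p_0$ with the following property. Let $p>p_0$ be prime, let $g\ge1$, and let $m$ of the classes $C_1,\dots,C_n$ be noncentral.
\begin{itemize}
\item For $2g+m\ge5$, the set $\X$ is a single $\Gamma$--orbit;
\item For $g=1$ and $m=2$, the set $\X$ is a single $\Gamma$--orbit provided the traces of the two noncentral classes are not equal up to sign;
\item For $g=2$ and $n=0$, the set $\X$ contains at least two $\Gamma$--orbits.
\end{itemize}
\end{thmA}

The constant is independent of $g$, $n$ and the classes. Taking one puncture with monodromy $\pm1$, we find that a closed surface of any genus $g\ge3$ has exactly two orbits of surjections onto $\PSL(2,\Fp)$: those which lift to $G$ and those which do not. For closed surfaces we can also pass to composite moduli.

\begin{thmB}
Let $\Sigma$ be closed of genus $g\ge3$, and let every prime factor of $N$ exceed $p_0$. Then $\Gamma$ acts transitively on the conjugacy classes of surjections $\pi\to\SL(2,\Z/N)$. Each such surjection is the reduction of a homomorphism $\pi\to\SL(2,\Z)$.
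\end{thmB}

The proof follows the plan which Goldman \cite{G03} used for real characters of the one-holed torus. He first moves a character until some simple closed curve is elliptic. The Dehn twist about that curve then rotates a conic, and the rotation is used to make a second curve elliptic. Over $\Fp$ an element generating a split torus replaces the irrational rotation, and Weil's bound replaces equidistribution; this translation is due to Bourgain, Gamburd and Sarnak \cite{BGS}. Our main step concerns the two-holed torus. We show that twisting about such curves carries the monodromy of a puncture to any admissible point of its conjugacy class, at the expense of a neighbouring handle. A single handle mapping onto $G$ then controls the whole surface.

Earlier classifications in higher complexity fix the finite group and let the surface grow. See Livingston \cite{Liv}, Dunfield--Thurston \cite{DT} and Catanese--L\"onne--Perroni \cite{CLP} for large $g$, and the theorem of Conway and Parker \cite{FV} for large $n$. The genus required there depends on the group. Theorem~A shows that for $\SL(2,\Fp)$ with $p$ large the exact threshold for closed surfaces is $3$. Kingsbury-Neuschotz \cite{KN} studies the four-holed sphere, and Meiri--Puder \cite{MP} study composite moduli for the Markoff surface. Golsefidy and Tamam \cite{GT} describe Zariski and $p$--adic orbit closures for general surfaces. The device of finding one generic handle and then cutting along curves goes back to work on $\mathrm{SU}(2)$--characters by Goldman \cite{G97} and Previte--Xia \cite{PX}.

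We use the theorem of the preprints \cite{Chen26,KN} as an input (Theorem~\ref{thm:chen}), and we obtain no value for $p_0$. We do not treat genus zero. Nor do we count the orbits when $(g,m)=(2,0)$, or when $(g,m)=(1,2)$ and the traces agree up to sign.

\medskip
\noindent\textbf{Notation and terminology.}
We write $[a,b]=aba^{-1}b^{-1}$ and $a^s=s^{-1}as$. An element of $G$ is \emph{maximal} if its eigenvalues are primitive roots modulo $p$. Such an element generates its centralizer in $G$. Polynomials may have coefficients in $\Fb$. \emph{Bounded} means bounded by an absolute constant, or by a function of $d$ when a degree $d$ is given. All statements are made for $p$ larger than such a bound. Only finitely many values of $d$ are used, and they do not depend on $g$ or $n$.

\section{The modular group}

We encode representations as words and list the mapping classes to be used. The formulas are checked in the appendix.

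\subsection{Words}
A \emph{word} $W$ is a finite sequence of letters. A letter is either a \emph{handle} $X=(a,b)\in G^2$ or a labelled \emph{puncture} $c\in G$. Put $\partial X=[a,b]$ and $\partial c=c$, and let $\partial W$ be the product over the letters in order. A handle is \emph{generating} if $\langle a,b\rangle=G$. Conjugating all entries by $s$ gives the word $W^s$.

A word is a representation of the free fundamental group of a punctured surface with one boundary circle, whose holonomy is $\partial W$. Write $W\sim W'$ if the words are related by an orientation-preserving homeomorphism which fixes the boundary and respects the labels. By the Dehn--Nielsen--Baer theorem \cite{ZVC}, every isomorphism of the free groups which preserves the boundary element, and the conjugacy class of each labelled puncture, arises in this way.

A subword may be replaced by an equivalent one. Words with $\partial W=1$ are representations of $\pi$, and equivalent words lie in one $\Gamma$--orbit.

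\subsection{Moves}
For subwords $U,V$ and $k\in\Z$ we have
\begin{gather}
(a,b)\sim(a,ba^k)\sim(ab^k,b)\sim(b^{-1},bab^{-1}),\label{eq:handle}\\
U\cdot V\sim V\cdot U^{\partial V}\sim V^{(\partial U)^{-1}}\cdot U,\label{eq:braid}\\
(a,b)\cdot V\sim(at^k,b^{t^k})\cdot V^{t^k},\qquad t=b^{-1}\partial V,\label{eq:twist}\\
(a,b)\cdot(c,e)\sim(at^k,b^{t^k})\cdot(c^{t^k},et^k),\qquad t=b^{-1}c.\label{eq:twist2}
\end{gather}
We call the last move in \eqref{eq:handle} the \emph{swap}. By \eqref{eq:braid}, any subsequence of letters can be brought to the front unchanged, the other letters being conjugated. The last two moves are powers of the Dehn twist about a simple closed curve with holonomy $t$.

To \emph{cut} a handle $(c,e)$ is to replace it by the two punctures $c$ and $ec^{-1}e^{-1}$. This cuts the surface along a curve. Homeomorphisms of the cut surface can be glued back. So if the cut of $W$ is equivalent to $U$, then $W$ is equivalent to a word whose cut is $U$.

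\section{Structure of $\SL(2,\Fp)$}

\subsection{Quadrics}
Let $A^*$ denote the adjugate of a $2\times2$ matrix $A$. The pairing $\langle A,B\rangle=\tr(A^*B)$ polarizes the determinant. For noncentral $\delta\in G$ put
\[
S_\delta=\{A\in\SL(2,\Fb):\tr A=\tr\delta\}.
\]
This irreducible quadric surface affinely spans the hyperplane $\tr A=\tr\delta$. Hence $A\mapsto\tr(AE)$ is nonconstant on $S_\delta$ for every nonscalar $E$. The conjugacy class of $\delta$ has at least $(p^2-1)/2$ elements, so no polynomial of bounded degree vanishes on it without vanishing on $S_\delta$. If $\tr\delta\ne\pm2$, the class consists of all $\Fp$--points of $S_\delta$.

\subsection{Generating pairs}
By Dickson's theorem \cite{Suz}, a subgroup of $G$ is proper exactly when it preserves a set of one or two points of $\mathbb P^1(\Fb)$, or is binary tetrahedral, octahedral or icosahedral. The last three groups have order at most $120$, and their elements have order at most $10$. Let $\T$ be the bounded set of numbers $\zeta+\zeta^{-1}$, where $\zeta\in\Fb^\times$ has order at most $10$.

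\begin{lemma}\label{lem:gen}
\textup{(i)} If $\tr b\notin\T$ and $\tr[a,b]\notin\{2,\tr b^2\}$, then $(a,b)$ is generating.

\textup{(ii)} For each $\kappa\ne2$ there is a generating pair with $b$ maximal and $\tr[a,b]=\kappa$. In particular every element of trace $\neq\pm2$ is the commutator of a generating pair.
\end{lemma}

\begin{proof}
(i) A common fixed point gives $\tr[a,b]=2$. If a pair of points is preserved and not fixed, then $b$ fixes both points and $a$ exchanges them, so $[a,b]=b^{-2}$. The order of $b$ excludes the other groups.

(ii) Take $b=\operatorname{diag}(\lambda,\lambda^{-1})$ maximal. Then $\tr[a,b]=2-(\lambda-\lambda^{-1})^2a_{12}a_{21}$. Choose $a$ with the required nonzero value of $a_{12}a_{21}$ and with $a_{11}\ne0$. It fixes neither eigenline of $b$ and does not exchange them.
\end{proof}

Conversely, the commutator of a generating pair is noncentral and has trace $\ne2$.

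\subsection{Character sums}

\begin{lemma}\label{lem:weil}
Let $f,h_1,\dots,h_r$, with $r\le2$, be nonzero rational functions over $\Fp$ of degree at most $d$. Suppose $f$ has a simple zero. Suppose each $h_i$ has a simple zero or pole at a point of $\mathbb P^1(\Fb)$ where $f$ and the other $h_j$ are finite and nonzero. Let $e\in\{1,2\}$. Then at least $p^{3/4}$ elements $\xi\in\Fp$ are such that $f(\xi)$ has order $(p-1)/e$ and every $h_i(\xi)$ is a nonzero square.
\end{lemma}

\begin{proof}
Let $\omega$ generate the character group of $\Fp^\times$. By M\"obius inversion over subgroups, the indicator function of the elements of order $(p-1)/e$ is $\sum_{j=0}^{p-2}\theta_j\omega^j$, with $\theta_0=p^{-o(1)}$ and $\sum|\theta_j|\le p^{o(1)}$. The indicator function of the squares is $(1+\omega^{(p-1)/2})/2$.

The count is therefore a combination of the sums $\sum_\xi\omega(F(\xi))$, where
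\[
F=f^j\prod h_i^{e_i(p-1)/2},\qquad e_i\in\{0,1\}.
\]
Unless $j$ and all $e_i$ vanish, $F$ has a zero or pole of order not divisible by $p-1$. Weil's bound \cite[Theorem 11.23]{IK} then makes the sum $O_d(\sqrt p)$. The remaining term contributes $p^{1-o(1)}$.
\end{proof}

\begin{lemma}\label{lem:max}
Let $(\alpha,\beta)\in\Fp^2$ be nonzero. For at least $p^{1/2}$ values $\mu\in\Fp^\times$, the number $\alpha\mu+\beta\mu^{-1}$ is the trace of a maximal element.
\end{lemma}

\begin{proof}
We solve $\alpha\mu+\beta\mu^{-1}=\lambda+\lambda^{-1}$ with $\lambda$ a primitive root. If $\alpha\beta\in\{0,1\}$, every such $\lambda$ gives a solution. Otherwise the discriminant $h(\lambda)=(\lambda+\lambda^{-1})^2-4\alpha\beta$ has simple zeros away from $0$ and $\infty$, and Lemma~\ref{lem:weil} applies with $f(\lambda)=\lambda$. Each $\mu$ arises from at most two $\lambda$.
\end{proof}

\section{One-holed tori ($g=1$, $m=1$)}

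The known theorem on generating pairs holds only up to conjugation. A handle inside a larger surface cannot be conjugated on its own, so we derive two statements in which the commutator is fixed exactly.

\subsection{The theorem of Chen and Kingsbury-Neuschotz}

\begin{thm}[{\cite[Corollaries 1.4 and 1.5]{Chen26}, using \cite{KN}}]\label{thm:chen}
For all sufficiently large primes $p$ and all $\kappa\in\Fp\setminus\{2\}$, the orientation-preserving mapping class group of the punctured torus acts transitively on the $\GL(2,\Fp)$--conjugacy classes of generating pairs $(a,b)$ of $G$ with $\tr[a,b]=\kappa$.
\end{thm}

Call $K\in G$ \emph{full} if $-K$ is maximal.

\begin{lemma}\label{lem:full}
Two generating handles with the same full commutator $K$ are equivalent.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:chen} the handles satisfy $X\sim (X')^s$ for some $s\in\GL(2,\Fp)$, and $s$ must centralize $K$. If $K$ has eigenvalues $-\nu^{\pm1}$, the eigenvalues of $K-1$ have ratio $\nu$. Since $\nu$ is a primitive root, $s$ is a power of $K-1$ up to a scalar. The elliptic involution gives $Y\sim Y^{K-1}$ for every generating handle $Y$ with commutator $K$; see the appendix.
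\end{proof}

\subsection{The quadric of a handle}
Let $X$ be generating, with $K=\partial X$. Put
\[
V_K=\{A:\tr(KA)=\tr A\}=(K^{-1}-1)^\perp,\qquad Q_K=V_K\cap\SL(2,\Fb).
\]
If $[a,b]=K$, then $Kb$ is conjugate to $b$, so $b\in Q_K$. Since $\det(K^{-1}-1)=2-\tr K\neq0$, the determinant has rank three on $V_K$. Thus $Q_K$ is an irreducible quadric surface which affinely spans $V_K$.

The trace is a nonzero linear form on $V_K$, because $K$ is not scalar. So is every form $A\mapsto\phi(Au)$, with $u$ a nonzero vector and $\phi$ a nonzero covector, because its normal vector has rank one.

\begin{proposition}\label{prop:quadric}
Let $L$ be a linear form over $\Fp$ which is nonzero on $V_K$. Let $\Phi$ be a polynomial of degree at most $d$ which is not identically zero on $Q_K$. Then $X\sim(a,b)$, where $\Phi(b)\ne0$ and $L(b)$ is the trace of a maximal element.
\end{proposition}

\begin{proof}
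By Theorem~\ref{thm:chen} and Lemma~\ref{lem:gen}(ii), we may assume $X=(u,v)$ with $v$ maximal. In an eigenbasis of $v$ the diagonal of $u$ is nonzero, since $X$ is generating. By Lemma~\ref{lem:max}, $u_i=uv^i$ is maximal for at least $p^{1/2}$ residues $i$ modulo $p-1$.

For each such $i$, the handles $(u_i,vu_i^j)$ are equivalent to $X$. Their second entries are all the $\Fp$--points of the conic cut from $Q_K$ by the plane $v\cdot\Span(1,u_i)$. If two of these planes coincide, then $u_i$ commutes with $u_{i'}$, and so $v^{i-i'}=\pm1$. Hence there are at least $p^{1/2}/2$ distinct planes.

The form $L$ vanishes on at most one of them, and $\Phi$ vanishes on at most $d$ of the conics. Parametrize one of the remaining conics by the eigenvalue $\mu$ of $u_i^j$. On it $L=\alpha\mu+\beta\mu^{-1}$ with $(\alpha,\beta)\ne0$, and $\Phi$ has at most $2d$ zeros. Apply Lemma~\ref{lem:max}.
\end{proof}

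We shall take $L(b)=\langle b,\delta\rangle=\tr(b^{-1}\delta)$. Say that $\delta\in G$ is \emph{blocked} by $K$ if this form vanishes on $V_K$, that is, if $\delta$ is a multiple of $K^{-1}-1$.

\begin{lemma}\label{lem:blocked}
The element $\delta$ is blocked by $K$ if and only if $K\delta^2=-1$. In that case $\delta$ is noncentral, $\tr\delta\ne0$, and $\tr(K\delta)=-\tr\delta$.
\end{lemma}

\begin{proof}
If $\delta=r(K^{-1}-1)$, then $\delta^{-1}=\delta^*=r(K-1)=-K\delta$. Conversely, $K\delta^2=-1$ gives $K^{-1}-1=-(\tr\delta)\delta$. The last assertions follow because $K$ is noncentral.
\end{proof}

\section{Two-holed tori ($g=1$, $m=2$)}

A generating handle followed by a puncture $\delta$ is a two-holed torus, whose other boundary has holonomy $D=K\delta$. We show that, for fixed $D$, the puncture can be moved throughout its conjugacy class.

\subsection{Moving a puncture}

\begin{thm}\label{thm:two}
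Let $\delta,\delta'$ be conjugate noncentral elements of $G$. Let $X,X'$ be generating handles with
\[
\partial X\cdot\delta=\partial X'\cdot\delta'=D.
\]
If $D$ is noncentral and $\tr D\ne\pm\tr\delta$, then $X\cdot\delta\sim X'\cdot\delta'$.
\end{thm}

Two propositions are needed.

\begin{proposition}\label{prop:move}
Let $X$ be generating with commutator $K$. Let $V$ be a word such that $\delta=\partial V$ is noncentral and not blocked by $K$. Let $\Psi$ be a polynomial of degree at most $d$ which is not identically zero on $S_\delta$. Then $X\cdot V\sim X'\cdot V^s$, where $s\in G$, the handle $X'$ is generating, and $\Psi(\delta^s)\ne0$.

If $D=K\delta$ is noncentral and $\tr D\ne\pm\tr\delta$, we may also require $\partial X'$ to be full.
\end{proposition}

\begin{proposition}\label{prop:join}
Let $\delta,D$ be noncentral, with $\tr D\ne\pm\tr\delta$ and $K=D\delta^{-1}$ full. There is a polynomial $\Psi$ of bounded degree, not identically zero on $S_\delta$, with the following property. Suppose $\delta'$ is conjugate to $\delta$ in $G$, that $\Psi(\delta')\neq0$, and that $K'=D\delta'^{-1}$ is full. Then $X\cdot\delta\sim X'\cdot\delta'$ for all generating handles $X,X'$ with commutators $K,K'$.
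\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:two} assuming the propositions]
By Lemma~\ref{lem:blocked} neither puncture is blocked. Use Proposition~\ref{prop:move} to make $\partial X$ full, and let $\Psi$ be given by Proposition~\ref{prop:join}. Use Proposition~\ref{prop:move} again, on the second word, to make $\partial X'$ full and $\Psi(\delta')\ne0$. Proposition~\ref{prop:join} now applies.
\end{proof}

\subsection{The twist as a rotation of a conic}
Let $X=(a,b)$ be generating with commutator $K$, let $\delta\in G$, and put $D=K\delta$ and $t=b^{-1}\delta$. Suppose $t$ is maximal, and use a basis in which $t=\operatorname{diag}(\lambda,\lambda^{-1})$. Conjugation by $t^k$ fixes the diagonal of $\delta$. It multiplies $\delta_{21}$ by $\sigma=\lambda^{2k}$ and $\delta_{12}$ by $\sigma^{-1}$. Here $\sigma$ runs over all nonzero squares.

The handle $X_k=(at^k,b^{t^k})$ has commutator $D(\delta^{t^k})^{-1}$, whose trace is
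\begin{gather}
\kappa(\sigma)=\alpha\sigma+\beta+\gamma\sigma^{-1},\label{eq:kappa}\\
\alpha=-D_{12}\delta_{21},\quad \beta=D_{11}\delta_{22}+D_{22}\delta_{11},\quad\gamma=-D_{21}\delta_{12}.\notag
\end{gather}

\begin{lemma}\label{lem:stay}
If $\tr b\notin\T$ and $\tr b^2\ne\tr K$, then $X_k$ is generating for all but at most four values of $\sigma$.
\end{lemma}

\begin{proof}
Since $\kappa(1)=\tr K\notin\{2,\tr b^2\}$, the function $\kappa$ takes each of these two values at most twice. Apply Lemma~\ref{lem:gen}(i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
Let $t$ be a diagonalizable element with no eigenvector in common with $\delta$. The orbit of $\delta$ under the centralizer of $t$ in $\SL(2,\Fb)$ is then the irreducible conic
\[
O_t=\{A\in S_\delta:\langle A,t\rangle=\langle\delta,t\rangle\}.
\]
This conic determines $\Span(1,t)$. So $\Psi$ vanishes on $O_t$ only if $t$ lies in one of at most $d$ two-dimensional subspaces.

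Apply Proposition~\ref{prop:quadric} with $L(b)=\tr(b^{-1}\delta)$. We obtain $X\sim(a,b)$ with $t=b^{-1}\delta$ maximal, and we may require that:
\begin{enumerate}
\item $\tr b\notin\T$ and $\tr b^2\ne\tr K$;
\item $t^{-1}=\delta^{-1}b$ preserves no eigenline of $\delta$;
\item $t^{-1}$ lies in none of the $d$ subspaces above.
\end{enumerate}
Indeed each requirement is ensured by the nonvanishing of boundedly many affine functions of $b$, none identically zero on $Q_K$. The elements $\delta^{t^k}$ are $(p-1)/2$ distinct points of $O_t$, and at most $2d$ of them are zeros of $\Psi$. The first assertion follows from \eqref{eq:twist} and Lemma~\ref{lem:stay}.

For the second assertion put $x=\tr t$, $y=\tr b$, $z=\tr\delta$ and $Z=\tr D$. Thus $x$ and $y$ are linear forms in $b$. We require in addition that:
\begin{enumerate}\setcounter{enumi}{3}
\item $t^{-1}$ preserves no eigenline of $D$;
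\item $\Theta:=y\bigl(((z-Z)^2-16)y+8(z+Z)x\bigr)-4(z+Z)^2\ne0$.
\end{enumerate}
If $\Theta$ vanished identically on $Q_K$, then by homogeneity $4(z+Z)^2\det$ would be a product of two linear forms on $V_K$. This is impossible, since $z+Z\ne0$ and $\det$ has rank three.

By (2) and (4),
\[
\alpha\gamma=(\delta_{11}\delta_{22}-1)(D_{11}D_{22}-1)\neq0,
\]
and hence
\[
(\beta\mp2)^2-4\alpha\gamma=(D_{11}\delta_{22}-D_{22}\delta_{11})^2+4(\delta_{11}\mp D_{11})(\delta_{22}\mp D_{22}).
\]
Now $\delta t^{-1}=b$ and $Dt^{-1}=aba^{-1}$ both have trace $y$. Therefore
\[
\delta_{11}=\frac{\lambda z-y}{\lambda-\lambda^{-1}},\qquad \delta_{22}=\frac{y-\lambda^{-1}z}{\lambda-\lambda^{-1}},
\]
and the same formulas hold for $D$ with $Z$ in place of $z$. Substitution gives
\begin{equation}\label{eq:crit}
(\beta-2)^2-4\alpha\gamma=\frac{(z-Z)^2(y^2-4)}{x^2-4},\qquad
(\beta+2)^2-4\alpha\gamma=\frac{\Theta}{x^2-4}.
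\end{equation}
Both are nonzero.

We seek a primitive root $\nu$ and a nonzero square $\sigma$ with $\kappa(\sigma)=-(\nu+\nu^{-1})$, that is,
\[
\alpha\sigma+\gamma\sigma^{-1}=T(\nu):=-\nu-\nu^{-1}-\beta .
\]
Let $r\in\Fb$ satisfy $r^2=\alpha\gamma$. By \eqref{eq:crit}, the functions $T+2r$ and $T-2r$ have simple zeros. These lie away from $0$ and $\infty$, and none is common to both. We apply Lemma~\ref{lem:weil} with $f(\nu)=\nu$, in two cases.
\begin{itemize}
\item If $r\notin\Fp$, make $T^2-4\alpha\gamma$ a nonzero square. The two solutions $\sigma$ lie in $\Fp$. Their product $\gamma/\alpha$ is a nonsquare, so one of them is a square.
\item If $r\in\Fp$, make both $\alpha(T+2r)$ and $\alpha(T-2r)$ nonzero squares. Then the solutions $\sigma$ lie in $\Fp$. They are squares, because $\alpha(T+2r)=(\alpha\sigma+r)^2/\sigma$.
\end{itemize}
Thus $\partial X_k$ is full for at least $p^{3/4}/2$ values of $\sigma$. Only boundedly many values were excluded in the first part of the proof.
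\end{proof}

\subsection{Choosing the axis of the twist}
For Proposition~\ref{prop:join} the endpoint $\delta'$ is prescribed, and we look for a curve whose twist reaches it.

\begin{proof}[Proof of Proposition~\ref{prop:join}]
The matrix $R=\delta-D=(1-K)\delta$ is invertible, and $\tr R\ne0$. It is not scalar: if $D=\delta-r$ with $r\ne0$, then taking determinants gives $r=\tr\delta$, whence $\tr D=-\tr\delta$. Nor is $\delta^{-1}R$ scalar, since $K$ is not. Let $\mathcal U$ consist of the eigenlines over $\Fb$ of $\delta$, $R$ and $\delta^{-1}R$. There are at most six.

We impose the following conditions on the traceless matrix $J=\delta-\delta'$:
\begin{enumerate}
\item[(a)] $J$ is invertible;
\item[(b)] $R^{-1}J$ has distinct eigenvalues;
\item[(c)] for $u\in\mathcal U$, the line $Ju$ differs from $u$, $Ru$ and $R^{-1}u$.
\end{enumerate}
They amount to the nonvanishing of a homogeneous polynomial of bounded degree on the space of traceless matrices. This polynomial is nonzero: for (a) and (b) because $\det$ has rank three on that space, and for (c) because $Ju$ can be any vector. For generic $J$ the point $\delta-rJ$ lies on $S_\delta$, where $r=\langle\delta,J\rangle/\det J\ne0$. So the polynomial defines a function $\Psi$ of $\delta'$ which is not identically zero on $S_\delta$.

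For a vector $\xi$ independent of $J\xi$, write matrices in the basis $(\xi,J\xi)$. The entries are rational functions of $[\xi]\in\mathbb P^1$:
\[
A_{11}=\frac{\det(A\xi,J\xi)}{\det(\xi,J\xi)},\quad
A_{22}=\frac{\det(\xi,AJ\xi)}{\det(\xi,J\xi)},\quad
A_{21}=\frac{\det(\xi,A\xi)}{\det(\xi,J\xi)}.
\]
Since $J^2$ is scalar, $J$ has zero diagonal. So $\delta$ and $\delta'$ have the same diagonal. Put
\[
f=-\frac{R_{11}}{R_{22}},\qquad h=\frac{\delta'_{21}}{\delta_{21}},\qquad
F=\frac{\delta_{11}^2}{f}+2\delta_{11}\delta_{22}+\delta_{22}^2f .
\]

By (b), $\det(R\xi,J\xi)$ has a simple zero $\xi_0$. By (c), $[\xi_0]\notin\mathcal U$. As $J\xi_0$ is parallel to $R\xi_0$, it is therefore parallel neither to $\xi_0$ nor to $\delta\xi_0$. At $\xi_0$ we thus have a basis, in which $R_{11}=0$, $R_{22}=\tr R\ne0$ and $\delta_{11}\ne0$. Hence $f$ has a simple zero at $\xi_0$, and $F$ has a pole there. In particular $F$ is nonconstant.

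Suppose $\tr\delta\ne\pm2$, and let $u$ be an eigenline of $\delta$. By (c), $h$ has a simple pole at $u$, while $f$ is finite and nonzero there. Suppose instead that $\tr\delta=\pm2$. Then $\det(\xi,\delta\xi)=r\,\ell(\xi)^2$ for a constant $r$ and a linear form $\ell$ over $\Fp$. Writing $\delta'=\delta^s$ with $s\in G$, we get $h=(\ell(s\xi)/\ell(\xi))^2$.

In either case Lemma~\ref{lem:weil} gives a point $[\xi]\in\mathbb P^1(\Fp)$, outside any prescribed bounded set, at which $f$ generates the nonzero squares and $h$ is a nonzero square. Write $f=\lambda^2$ and $h=\lambda^{2k}$ at this point. Let $t=\operatorname{diag}(\lambda,\lambda^{-1})$ in the basis $(\xi,J\xi)$. The matrices $\delta^{t^k}$ and $\delta'$ have the same diagonal, the same nonzero lower left entry and the same determinant. So $\delta^{t^k}=\delta'$.

Put $b=\delta t^{-1}$. Then $(\tr b)^2=F(\xi)$. Since $F$ is nonconstant, we may choose $\xi$ so that $\tr b\notin\T$ and $\tr b^2\notin\{\tr K,\tr K'\}$. Moreover
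\[
\tr b-\tr(Dt^{-1})=R_{11}\lambda^{-1}+R_{22}\lambda=0 .
\]
Hence $Dt^{-1}=aba^{-1}$ for some $a\in G$. It follows that $[a,b]=K$ and $b^{-1}\delta=t$. By \eqref{eq:twist},
\[
(a,b)\cdot\delta\sim(at^k,b^{t^k})\cdot\delta' .
\]
These two handles have commutators $K$ and $K'$, and are generating by Lemma~\ref{lem:gen}(i). By Lemma~\ref{lem:full} they are equivalent to $X$ and $X'$.
\end{proof}

\section{Transitivity ($2g+m\ge5$)}

We first add punctures and then handles. The reduction which starts the argument, Theorem~\ref{thm:reduce} below, is proved in the last section.

\subsection{Tori with at least three punctures}

\begin{proposition}\label{prop:torus}
Let $m\ge3$, let $C_1,\dots,C_m$ be noncentral classes, and let $\eps=\pm1$. All words $W=X\cdot c_1\cdots c_m$ with $X$ generating, $c_j\in C_j$ and $\partial W=\eps$ are equivalent.
\end{proposition}

\begin{proof}
Write $K=\partial X$, and let $S_j$ be the quadric containing $C_j$. By \eqref{eq:braid} we can bring the $i$-th puncture next to $X$ without changing the others. It becomes
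\[
\delta_i=(c_1\cdots c_{i-1})c_i(c_1\cdots c_{i-1})^{-1},
\quad\text{and}\quad
K\delta_i=\eps(c_1\cdots\widehat{c_i}\cdots c_m)^{-1}.
\]
After altering $X$ and $\delta_i$ we can return the puncture to its place. In this way Proposition~\ref{prop:move} and Theorem~\ref{thm:two} change $X$ and $c_i$ and nothing else. Call $i$ blocked if $\delta_i$ is. By Lemma~\ref{lem:blocked} this means
\begin{equation}\label{eq:cyc}
c_i=-\eps\,c_{i+1}\cdots c_m\,c_1\cdots c_{i-1}.
\end{equation}
Each $c_j$ occurs once in this equation. So if $j$ is not blocked, we can move $c_j$ so that any chosen index $i$ is not blocked.

\emph{Step 1: we may assume that $1$ is not blocked.} It suffices to unblock some index. If all are blocked, then by induction on $i$ every $c_i$ is a multiple of $K^{-1}-1$, so $c_i=\pm c_1$. The element $\delta=c_1c_2=\pm K^{-1}$ is noncentral. It is not a multiple of $c_1$, so it is not blocked. Apply Proposition~\ref{prop:move} to $V=c_1\cdot c_2$, obtaining $\delta^s\ne\delta$. Then $c_1^s\ne\pm c_3$, so the new word has an index which is not blocked.

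\emph{Step 2: general position.} Suppose $1$ is not blocked, and let $\Phi$ be a polynomial of bounded degree which is not identically zero on $S_1\times S_2$. Move $c_1$ so that $\Phi(c_1,\cdot)$ is not identically zero on $S_2$ and $2$ is not blocked. Then move $c_2$ so that $\Phi(c_1,c_2)\ne0$. The entries $c_3,\dots,c_m$ are unchanged. Note that $\tr(c_1c_2E)$ is nonconstant on $S_1\times S_2$ for every $E\in G$.

\emph{Step 3: prescribing $c_3,\dots,c_m$.} Fix targets $c_i^\circ\in C_i$, for $i\ge3$, with noncentral product. We install them one at a time. At stage $i$, let $E'$ be the product $c_3\cdots c_m$ with $c_i$ omitted, and $E''$ the product with $c_i$ replaced by $c_i^\circ$. By Step 2 we may arrange
\[
\tr(c_1c_2E')\notin\{\pm2,\pm\tr c_i\},\qquad \tr(c_1c_2E'')\ne\pm2,\qquad c_1\ne-\eps c_2E''.
\]
By the second condition and Lemma~\ref{lem:gen}(ii), there is a generating handle with commutator $\eps(c_1c_2E'')^{-1}$. By the first, Theorem~\ref{thm:two} replaces $c_i$ by $c_i^\circ$. By the third, $1$ is not blocked afterwards.

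\emph{Step 4: the first two punctures.} Consider two words which have undergone Step 3, with first punctures $(c_1,c_2)$ and $(c_1',c_2')$. Put $E=c_3^\circ\cdots c_m^\circ$. Since $E$ is noncentral, Step 2 lets us arrange $\tr(c_2E)\notin\{\pm2,\pm\tr c_1\}$ in the first word. We can then arrange
\[
\tr(c_1'E)\notin\{\pm2,\pm\tr c_2\},\qquad\tr(c_1'c_2E)\ne\pm2
\]
in the second. Two applications of Theorem~\ref{thm:two} lead from $(c_1,c_2)$ through $(c_1',c_2)$ to $(c_1',c_2')$, and end with the handle of the second word.
\end{proof}

\subsection{Higher genus}

\begin{lemma}\label{lem:second}
Let $X$ be generating and let $Y$ be any handle. Then $X\cdot Y\sim X'\cdot Y'$, where $X'$ is generating and the first entry of $Y'$ is maximal.
\end{lemma}

\begin{proof}
Write $Y=(c,e)$ and $K=\partial X$. By \eqref{eq:handle}, any of $c$, $e^{-1}$, $ce^{-1}$ can be made the first entry. They are not all multiples of the invertible nonscalar matrix $K^{-1}-1$, so we may assume that $c$ is not blocked. If $c$ is central and $\tr e=0$, apply the swap. The new first entry is noncentral, and is not blocked by Lemma~\ref{lem:blocked}. Thus we may also assume that $c$ is noncentral or $\tr e\ne0$.

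By Proposition~\ref{prop:quadric}, $X\sim(a,b)$ with $t=b^{-1}c$ maximal and with $b$ as in Lemma~\ref{lem:stay}. If $c$ is noncentral, we also require that $t$ preserve no eigenline of $c$. In an eigenbasis of $t$, the matrices $e$ and $ec$ do not both have zero diagonal, for that would make $c$ diagonal and $\tr e=0$. Replacing $e$ by $ec$ if necessary, assume that the diagonal of $e$ is nonzero.

By Lemma~\ref{lem:max}, $et^k$ is maximal for at least $p^{1/2}$ residues $k$ modulo $p-1$. By Lemma~\ref{lem:stay}, the handle $(at^k,b^{t^k})$ is generating for one of these. Apply \eqref{eq:twist2} and then swap the second handle.
\end{proof}

\begin{thm}\label{thm:reduce}
If a word contains a handle and its entries generate $G$, then it is equivalent to a word which begins with a generating handle.
\end{thm}

\begin{proof}[Proof of the first two parts of Theorem~A assuming Theorem~\ref{thm:reduce}]
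Move the central punctures to the end and discard them. We are left with words having $m$ noncentral punctures and $\partial W=\eps$, for a fixed sign $\eps$. By Theorem~\ref{thm:reduce} and \eqref{eq:braid}, we may assume that the first handle is generating, that the other handles follow it, and that the punctures come last in their given order.

Let $g=1$. For $m\ge3$ apply Proposition~\ref{prop:torus}. For $m=2$, conjugate so that the two given words have the same $c_2$, and apply Theorem~\ref{thm:two} with $D=\eps c_2^{-1}$. Such words exist: choose the $c_j$ so that their product has trace $\ne\pm2$, and use Lemma~\ref{lem:gen}(ii).

Let $g\ge2$. By Lemma~\ref{lem:second} and \eqref{eq:braid}, we may assume that $a_2,\dots,a_g$ are maximal. We claim that two such words $W,W'$ are equivalent if $\tr a_i=\tr a_i'$ for all $i\ge2$. Cutting these $g-1$ handles leaves a torus with $2g-2+m\ge3$ noncentral punctures. By Proposition~\ref{prop:torus}, we may assume that $W$ and $W'$ have the same cut. Then $a_i=a_i'$, and $b_i^{-1}b_i'$ centralizes $a_i$. So it is a power of $a_i$, and \eqref{eq:handle} proves the claim.

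Now let $W,W'$ be any two such words. Choose a third word, with the same puncture classes and boundary, whose $i$-th handle for $i\ge2$ has entries conjugate to $a_i$ and $a_i'$. Choose the second handle with commutator of trace $\ne\pm2$, which the formula in the proof of Lemma~\ref{lem:gen}(ii) permits. Conjugate it so that the commutator required of the first handle also has trace $\ne\pm2$. Then choose the first handle to be generating.

By the claim, the third word is equivalent to $W$. After swapping its last $g-1$ handles, it is equivalent to $W'$. The same construction shows that $\X$ is nonempty.
\end{proof}

\section{Closed surfaces ($n=0$)}

\subsection{Genus two}
The third part of Theorem~A is the finite counterpart of an observation of March\'e and Wolff \cite{MW} about real representations.

The hyperelliptic involution $\iota$ is central in $\Gamma$ and preserves every unoriented simple closed curve up to isotopy. It therefore fixes every $\SL(2)$--character. For $\rho$ surjective, $\rho\circ\iota$ is conjugate to $\rho$ by an element of $\PGL(2,\Fp)$. The class of this element modulo $\PSL(2,\Fp)$ is well defined, and is constant on $\Gamma$--orbits.

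On the first handle $\iota$ acts as the elliptic involution. If that handle is generating, the invariant is thus the square class of $\det(K-1)=2-\tr K$, by the appendix. Lemma~\ref{lem:gen}(ii) shows that both classes occur among the words $(a,b)\cdot(b,a)$.

\subsection{Composite moduli}
Define $\rho_0\colon\pi\to\SL(2,\Z)$ by
\[
\rho_0(a_1)=\begin{bmatrix}1&2\\0&1\end{bmatrix},\qquad
\rho_0(a_2)=\begin{bmatrix}1&0\\-2&1\end{bmatrix},
\]
sending the other generators to $1$. It is surjective modulo every odd integer, and $\tr\rho_0(a_1a_2)=-2$.

Let $p>\max(p_0,5)$, and let $M$ be an even integer prime to $p$. Let $\Lambda$ be the normal subgroup of $\Gamma$ generated by the $M$-th powers of the twists about nonseparating curves.

\begin{proposition}\label{prop:lift}
For $g\ge3$ and $k\ge1$, the group $\Lambda$ is transitive on conjugacy classes of surjections $\pi\to\SL(2,\Z/p^k)$.
\end{proposition}

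\begin{proof}[Proof of Theorem~B assuming Proposition~\ref{prop:lift}]
Enlarge $p_0$ to at least $5$, and induct on the number of prime factors. Write $N=N'p^k$, where $p$ is the largest prime factor and $p\nmid N'$. Then $M=2\,|\SL(2,\Z/N')|$ is prime to $p$, and $\Lambda$ fixes every class of representations into $\SL(2,\Z/N')$.

Move a given surjection so that it is conjugate to $\rho_0$ modulo $N'$. Then use $\Lambda$ to make it conjugate to $\rho_0$ modulo $p^k$ as well. The lifting statement follows, since $\SL(2,\Z)$ maps onto $\SL(2,\Z/N)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $k=1$. Lickorish's generators of $\Gamma$ \cite{FM} are the twists about the $a_i$, the $b_i$, and $g-1$ further curves. These last bound discs in the handlebody in which the $b_i$ bound discs. Under $\rho_0$ all these curves have trivial or unipotent holonomy. So each generator $T$ acts on $\rho_0$ modulo $p$ as $T^{Mj}$ does, where $Mj\equiv1\pmod p$. As $\Lambda$ is normal, the orbits of $\rho_0$ under $\Lambda$ and $\Gamma$ coincide. Apply Theorem~A.

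It remains to pass from $p^j$ to $p^{j+1}$. Suppose $\rho\equiv\rho_0\pmod{p^j}$. Modulo $p^{j+1}$ we have $\rho=(1+p^j\zeta)\rho_0$, where $\zeta$ is a cocycle with values in $\mathfrak{sl}_2(\Fp)$. Conjugation changes $\zeta$ by any coboundary.

Let $\mathcal S$ be the set of nonempty products of distinct elements of the list $a_1,b_1^{-1},\dots,a_g,b_g^{-1}$, taken in that order. By the appendix, each $\gamma\in\mathcal S$ is represented by a nonseparating simple loop. Also $\rho_0(\gamma)=\pm(1+N_\gamma)$ with $N_\gamma$ nilpotent.

If $A\in\SL(2,\Z_p)$ is congruent to $1+N_\gamma$ modulo $p$, then for $p\ge5$ the Cayley--Hamilton recursion gives $A^p\equiv1+pN_\gamma\pmod{p^2}$. Hence
\[
\rho(\gamma)^{Mp^j}\equiv1+Mp^jN_\gamma\pmod{p^{j+1}}.
\]
So the $Mp^j$-th power of the twist about $\gamma$ fixes $\rho$ modulo $p^j$. It adds to $\zeta$ a cocycle whose class is Poincar\'e dual to $\pm M\,\gamma\otimes N_\gamma$; compare \cite{G86}. It suffices to show that these classes span $H^1(\pi,\mathfrak{sl}_2(\Fp))$.

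By Poincar\'e duality, this means that a cocycle $\eta$ with $\tr(\eta(\gamma)N_\gamma)=0$ for all $\gamma\in\mathcal S$ is a coboundary. Over $\Fp[\epsilon]/(\epsilon^2)$, the representations $(1+\epsilon\eta)\rho_0$ and $\rho_0$ have equal traces on $\mathcal S$. These traces generate the ring of all trace functions over $\Z$ \cite{Hor}, so the characters agree. Since $\rho_0$ is absolutely irreducible modulo $p$, the two representations are conjugate \cite{Car}. Thus $\eta$ is a coboundary.
\end{proof}

\section{Reduction to a generating handle}

We deduce Theorem~\ref{thm:reduce} from a statement over $\C$. Words and moves make sense over any group. A subgroup of $\SL(2,\C)$ is Zariski dense unless it preserves a set of one or two points of $\mathbb P^1$ or has order at most $120$.

\subsection{Passage to characteristic zero}

\begin{proposition}\label{prop:complex}
Suppose a word over $\SL(2,\C)$ begins with a handle, and its entries generate a Zariski dense subgroup. Then it is equivalent to a word whose first letter is a handle generating a Zariski dense subgroup.
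\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:reduce} assuming Proposition~\ref{prop:complex}]
An irredundant generating set of $\PSL(2,\Fp)$, and hence of $G$, has at most four elements \cite{WS}. Bring a handle and at most four further letters to the front, so that together they generate $G$. It suffices to treat this subword. So only finitely many types of surface need be considered.

Suppose there are counterexamples $W_i$ of one type, for primes $p_i\to\infty$. A nonprincipal ultraproduct of the fields $\overline{\mathbb F}_{p_i}$ is isomorphic to $\C$, and the $W_i$ define a word $W$ over it. The conditions of preserving one or two points, or having order at most $120$, are first-order conditions on a tuple of matrices. They characterize both the proper subgroups of $G$ and the subgroups of $\SL(2,\C)$ which are not dense.

By {\L}o\'s's theorem, $W$ generates a Zariski dense group. Some mapping class makes its first handle Zariski dense. The same mapping class makes the first handle of $W_i$ generating for infinitely many $i$, a contradiction.
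\end{proof}

\subsection{A curve of infinite order}
We use the following theorem of Biswas, Gupta, Mj and Whang \cite{BGMW}. On a surface of positive genus with any number of punctures, a semisimple representation into $\SL(2,\C)$ whose character has finite mapping class group orbit has finite or dihedral image. In particular it is not Zariski dense.

\begin{lemma}\label{lem:infinite}
A Zariski dense representation of a surface of positive genus into $\SL(2,\C)$ sends some nonseparating simple closed curve to an element of infinite order.
\end{lemma}

\begin{proof}
Suppose not. The matrix entries lie in a finitely generated field, and only finitely many roots of unity have degree at most two over it. So nonseparating simple closed curves have only finitely many traces.

Every separating simple closed curve is a boundary component of an embedded two-holed torus. By Fricke's relations \cite{G09}, the two boundary traces of a two-holed torus are the roots of a monic quadratic. Its coefficients are fixed polynomials in the traces of six nonseparating curves. Hence the simple closed curves altogether have finitely many traces.

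The traces of finitely many simple closed curves generate the coordinate ring of the character variety \cite{GX}. So the orbit is finite, contradicting \cite{BGMW}.
\end{proof}

\subsection{Enlarging the handle}

\begin{proof}[Proof of Proposition~\ref{prop:complex}]
Suppose that no equivalent word begins with a Zariski dense handle. For a word beginning with $(a,b)$, let $\Delta$ consist of its punctures and of the elements $c,e^{-1}$ for each of its other handles $(c,e)$. Then $a$, $b$ and $\Delta$ generate the image.

Given $\delta\in\Delta$, bring its letter to the second place, swapping if necessary. Apply \eqref{eq:twist} or \eqref{eq:twist2} with $k=1$. The new first handle is conjugate to $(b^{-1}\delta a,b)$. Therefore
\begin{equation}\label{eq:small}
\langle\delta a,b\rangle\text{ is not Zariski dense, for every }\delta\in\Delta .
\end{equation}

By Lemma~\ref{lem:infinite} we may assume that $b$ has infinite order. If $b$ is parabolic, every group containing it which is not dense fixes its fixed point. Then $a$ and all $\delta\in\Delta$ fix that point, a contradiction.

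So $b$ is semisimple. A group containing it which is not dense either preserves its pair of fixed points or fixes one of them. The elements $a$ and $\delta a$, for $\delta\in\Delta$, cannot all preserve the pair. Hence some equivalent word begins with a handle whose second entry is semisimple of infinite order, and whose first entry fixes exactly one of the two fixed points. After a swap and a choice of coordinate on $\mathbb P^1$, this handle is
\[
a(z)=\mu z,\qquad b(z)=\nu z+\theta,
\]
where $\theta\ne0$ and $\mu$ is not a root of unity. Let $\Delta$ now refer to this word.

The handles $(a,ba^j)$ are equivalent to $(a,b)$. For all but at most one $j$, the multiplier $\nu\mu^j$ is not a root of unity. The fixed points of $ba^j$ are then $\infty$ and $\eta_j=\theta/(1-\nu\mu^j)$, and the $\eta_j$ are distinct.

Suppose some $\delta\in\Delta$ moves $\infty$. Then so does $\delta a$. By \eqref{eq:small} applied to $(a,ba^j)$, the map $\delta a$ either fixes $\eta_j$ or sends $\infty$ to $\eta_j$. This can happen for at most three values of $j$, a contradiction. So the whole image fixes $\infty$, which contradicts its density.
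\end{proof}

This completes the proofs of Theorem~\ref{thm:reduce} and of Theorems A and B.

\section*{Appendix: Formulas for mapping classes}

\subsection*{A-1 Twists}
The substitutions \eqref{eq:handle} and \eqref{eq:braid} are invertible, and multiplying out shows that they preserve the boundary. For \eqref{eq:twist}, write $[a,b]\,\partial V=(aba^{-1})\,t$. The substitution fixes both $aba^{-1}$ and $t$, and its inverse is obtained by replacing $k$ with $-k$. For \eqref{eq:twist2}, write $[a,b][c,e]=(aba^{-1})\,t\,(ec^{-1}e^{-1})$. All three factors are fixed.

\subsection*{A-2 The elliptic involution}
The substitution
\[
(a,b)\longmapsto\bigl((ba)a^{-1}(ba)^{-1},\ (ba)b^{-1}(ba)^{-1}\bigr)
\]
preserves $K=[a,b]$. Suppose $\tr K\neq2$. The matrix $E=ab-ba=(K-1)ba$ is invertible and satisfies $\tr E=\tr(Ea)=\tr(Eb)=0$. So $a^E=a^{-1}$ and $b^E=b^{-1}$. The substitution therefore takes $(a,b)$ to $(a,b)^{K-1}$.

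\subsection*{A-3 Ordered products}
By \eqref{eq:handle}, each of $a$, $b^{-1}$ and $ab^{-1}$ is the first entry of a handle equivalent to $(a,b)$. Applying \eqref{eq:twist2} with $k=1$ to $(ab,b)\cdot(c,e)$ gives a word with first entry $ac$. With \eqref{eq:braid} and induction, every element of $\mathcal S$ is the first entry of a word equivalent to the standard generating word of $\pi$. It is therefore represented by a nonseparating simple loop.

\end{document}
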